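\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\usepackage[top=3cm,bottom=2cm,left=2cm,right=2cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ntn}[thm]{Notation}
\numberwithin{equation}{section}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Dd}{\mathcal{D}}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\Vv}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ndim}{\operatorname{dim_{nuc}}}
\newcommand{\cdim}{\operatorname{cdim}}
\newcommand{\her}{\operatorname{her}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Prim}{\operatorname{Prim}}
\newcommand{\diag}{\operatorname{diag}}

\title[Commutative subquotients and nuclear dimension]{Commutative subquotients determine
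finite nuclear dimension to within three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be a separable $C^*$-algebra, and let $d$ be the supremum of the dimensions of
the spaces $X$ for which $C_0(X)$ is a hereditary subalgebra of a quotient of $A$. We
prove that the nuclear dimension of $A$ either is infinite or lies between $d$ and $d+3$.
We first cover a neighbourhood of the commutative subquotients with $d+2$ colours, and
then use central sequences to cover the rest with two. It follows that, up to an additive
error of at most three, nuclear dimension is subadditive under tensor products and does
not increase under arbitrary iterated extensions.
\end{abstract}

\maketitle

\section{Introduction}

The nuclear dimension of Winter and Zacharias \cite{WZ} agrees with covering dimension on
commutative $C^*$-algebras. Elsewhere its exact value is often much lower than the
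construction of an algebra suggests. Ruiz, Sims and S{\o}rensen \cite{RSS} showed that it
is $1$ for all UCT-Kirchberg algebras, so that torsion in $K$-theory does not raise it.
Finite nuclear dimension is now known to be at most $1$ for simple algebras
\cite{BBSTWW,CETWW,CE} and for $\mathcal{O}_\infty$-stable algebras \cite{BGSW}. Recent
preprints prove the same for algebras with no elementary subquotients \cite{OAI} and for
uniform Roe algebras \cite{GLZZ}. What, then, can make nuclear dimension large but
finite? There is one evident source. Put
\[
\cdim(A)=\sup\{\dim X \mid C_0(X)\text{ is a nonzero hereditary subalgebra of a quotient of }A\},
\]
with $\cdim(A)=0$ if there is no such $X$. Then $\cdim(A)\le\ndim(A)$ by the permanence
properties in \cite[Section~2]{WZ}. We prove that, up to a universal constant, there is no
other source: \emph{every separable $C^*$-algebra $A$ of finite nuclear dimension satisfies}
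\begin{equation}\label{eq:main}
\cdim(A)\le\ndim(A)\le\cdim(A)+3 .
\end{equation}
Nothing is assumed about ideals, traces or the UCT, and the elementary and non-elementary
points of $\Prim(A)$ may both be dense.

Schafhauser, Tikuisis and White ask whether $\cdim(A)\le1$ forces
$\ndim(A)\in\{0,1,\infty\}$, and whether the nuclear dimension of an extension is the
maximum of those of the ideal and the quotient \cite[Problems LXXXI and LXXXII]{STW}. For
the first question, \eqref{eq:main} excludes every finite value above $4$; we know of no
earlier bound, even for algebras of real rank zero. For the second, the best general
estimate has been $\ndim(I)+\ndim(A/I)+1$ \cite[Proposition~2.9]{WZ}, although Evington,
Faurot and Schafhauser \cite{EFS} come within $1$ of the maximum for full extensions with
stable ideal, under a faithfulness condition on the quotient. We come within $3$ of the
maximum for all extensions of separable algebras, and indeed for composition series of any
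length. Similarly, the multiplicative estimate for tensor products
\cite[Proposition~2.3]{WZ} becomes additive: for $r$ factors of nuclear dimension $1$, the
bound $2^r-1$ is replaced by $r+3$. We do not settle the two problems in their exact form.
Kirchberg algebras show that the constant $3$ in \eqref{eq:main} cannot be replaced by $0$,
and we do not know whether it can be replaced by $1$ or $2$.

Recall that a completely positive (c.p.) map has \emph{order zero} if it preserves
orthogonality of positive elements. A separable $C^*$-algebra $A$ has $\ndim(A)\le n$ if
there are finite-dimensional $C^*$-algebras $F_{i,k}$ ($0\le i\le n$, $k\in\NN$),
completely positive contractive (c.p.c.) maps $\psi_{i,k}:A\to F_{i,k}$ and c.p.c.\
order-zero maps $\phi_{i,k}:F_{i,k}\to A$ with $\sum_i\phi_{i,k}\psi_{i,k}(a)\to a$ for all
$a\in A$. The indices $i$ are the \emph{colours}. If the maps
$\sum_i\phi_{i,k}:\bigoplus_iF_{i,k}\to A$ can be taken contractive, then $A$ has
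\emph{decomposition rank} at most $n$ \cite{KW}.

The proof produces a central sequence $u$ such that $1-u$ needs $\cdim(A)+2$ colours and
$u$ needs two. The element $1-u$ is concentrated near commutative subquotients, and there
is no bound on how many of these are involved. We merge their colourings without adding
colours by a noncommutative form of the saturated unions of Bell and Dranishnikov
\cite{BD}. This step uses Lin's theorem on almost commuting matrices \cite{Lin}, which
Brake and Winter \cite{BW} used to compute the nuclear dimension of the Toeplitz algebra.
Away from commutative subquotients, the central sequence algebra has no characters. The
idea of exploiting this through tensor powers comes from \cite{DT,KR}, and was carried
through in \cite{OAI} when there are no characters at all. In our setting the region
without characters has a boundary that does not commute with the central sequences we
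need. We therefore take $u$ to be an average over many tensor factors, and construct a
unitary that commutes with $u$ and is uniformly distributed relative to it. This unitary
splits $u$ into two pieces of one colour each, in the manner of \cite{BBSTWW}. As in
\cite{OAI}, each piece is compared with a finite-dimensional model from which it differs
by an error of small size. Our factorisations of central sequence algebras follow Robert
and Tikuisis \cite{RT}, and our comparison argument follows Robert \cite{Rob}.

Section~\ref{sec:small} restates nuclear dimension in terms of central partitions of unity.
Section~\ref{sec:low} colours neighbourhoods of commutative subquotients. In
Section~\ref{sec:central} we construct $u$, and in Section~\ref{sec:two} we show that it
needs only two colours. Section~\ref{sec:main} contains the main theorem and its
consequences. The proofs do not use the preprints mentioned above.

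\section{Ultrapowers and small elements}\label{sec:small}

In Sections \ref{sec:small}--\ref{sec:two}, $A$ is a separable unital $C^*$-algebra with
$n:=\ndim(A)<\infty$, and $d:=\cdim(A)$.

We write $\her(a)$ for the hereditary subalgebra generated by a positive element $a$, and
$\precsim$ for Cuntz subequivalence. By \cite{WZ0}, a c.p.c.\ order-zero map
$\phi:E\to E'$ has the form $\phi=s\pi(\cdot)$, where $\pi:E\to (E')^{**}$ is a
homomorphism, the \emph{supporting homomorphism}, and $s$ is a positive contraction
commuting with $\pi(E)$. If $E$ is unital, then $s=\phi(1)$. For $f\in C_0(0,1]_+$, the map
$f(\phi):=f(s)\pi(\cdot)$ is an order-zero map into $E'$. Order-zero maps preserve
$\precsim$. Those with finite-dimensional domain lift along quotient maps, because cones
over finite-dimensional algebras are projective.

An \emph{ultrapower} is an algebra $B=A_\omega$, where $\omega$ is a free ultrafilter on a
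countable set. We put $B^c=B\cap A'$, and call its elements \emph{central}. If the $B_k$
are ultrapowers, then so is the ultraproduct $\prod_\omega B_k$, with index set the
disjoint union of those of the $B_k$. It contains $A_\omega$, and $\prod_\omega B_k^c$
commutes with $A_\omega$.

A map of index sets carrying $\omega'$ to $\omega$ induces an inclusion
$A_\omega\subseteq A_{\omega'}$, which we call an \emph{enlargement}. Ultraproducts of
enlargements are enlargements, and $B_\omega$ is an enlargement of both $B$ and
$A_\omega$. Put $B^{(1)}=B$, and if $B^{(m)}=A_{\omega_m}$, put $B^{(m+1)}=B_{\omega_m}$.
Then $B^{(m)}$ contains $m$ copies of $B$, and the $(j+1)$st copy of $B^c$ commutes with
$B^{(j)}$.

We use Kirchberg's $\eps$-test \cite[Lemma~1.10]{BBSTWW}: if every finite subset of a
countable family of conditions $\lim_\omega f_k(x_k)=0$ can be met to within any
$\eps>0$, then a single choice of $(x_k)$ meets them all exactly.

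\begin{dfn}
A subspace of $B=A_\omega$ is \emph{matricial} if it has the form
$X=\prod_\omega\theta_k(F_k)$, where the $F_k$ are finite-dimensional and the
$\theta_k:F_k\to A$ are c.p.\ order-zero maps. Let $S$ be a $C^*$-algebra with
$A\subseteq S\subseteq B$. A positive element $h\in B\cap S'$ is \emph{$S$-small} if $hS$ is
contained in a matricial subspace. We abbreviate $A$-small to \emph{small}.
\end{dfn}

On a simple summand, $\theta_k$ has the form $x\mapsto x\otimes a$ with $a\ge0$. After
rescaling and discarding summands, we may assume that $\|a\|=1$ on each of them. So
$X=\theta(Q)$, where $Q=\prod_\omega F_k$ and $\theta$ is an isometric order-zero map with
c.p.\ inverse that satisfies $\|\theta(x)\theta(y)\|=\|xy\|$. If $h$ is an $S$-small
contraction with $hS\subseteq X$, then $\psi(x):=\theta^{-1}(hx)$ is therefore a c.p.c.\
order-zero map $S\to Q$. Put $t=\psi(1)$. Multiplying $x\theta(t)=\theta(\psi(x))$ on the
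right by the supporting homomorphism of $\theta$ gives
\begin{equation}\label{eq:module}
x\,\theta(ty)=\theta(\psi(x)y)\qquad(x\in S,\ y\in Q).
\end{equation}
For $f,g\in C_0(0,1]_+$, put $h_{f,g}=f(\theta)(g(t))$. By \eqref{eq:module} and
polynomial approximation, $xh_{f,g}=f(\theta)(g(\psi)(x))=h_{f,g}x$. So each $h_{f,g}$ is
$S$-small. Also $h_{f,g}h_{f',g'}=h_{ff',gg'}$.

The range of an order-zero map from a finite-dimensional algebra to $B$ is matricial, and
so is an ultraproduct of matricial subspaces. Small elements remain small in enlargements.
If $h_k\in B_k$ are small contractions, then $(h_k)\in\prod_\omega B_k$ is
$A_\omega$-small. Its product with any positive element of $A_\omega^c$ is then small.

\begin{lem}\label{lem:orth}
Let $B$ be an ultrapower.
\begin{enumerate}
\item If $X,Y\subseteq B$ are matricial and $XY=0$, then $X+Y$ is matricial.
\item The set of small elements of $B$ is closed under norm limits, conjugation by central
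unitaries, and finite orthogonal sums.
\end{enumerate}
\end{lem}
\begin{proof}
(1) We use a perturbation argument as in \cite{RS}. Let $\theta=s\pi(\cdot):F\to A$ be
c.p.c.\ of order zero, and let $a$ be a positive contraction with $\|a-s\|<\delta$. Put
$c=(s-2\delta)_+$, and take a positive contraction $e\in C^*(s)$ with $e^2(s-\delta)=c$.
Let $x=a^{1/2}e$ have polar decomposition $v|x|$. Then $c\le x^*x\le c+2\delta$, so
$\theta'(q)=vc\pi(q)v^*$ is an order-zero map into $\her(a)$. Moreover
\[
\|vc^{1/2}-s^{1/2}\|\le\big\|c^{1/2}-|x|\big\|+\|x-s^{1/2}\|\le4\sqrt\delta,
\]
so $\|\theta'-\theta\|\le8\sqrt\delta$. Now lift the images of the units under the maps
defining $X$ and $Y$ to orthogonal positive contractions, and apply this in each
coordinate. The perturbed maps define the same subspaces and have orthogonal ranges, so
their direct sums have order zero.

(2) Norm limits are handled by the $\eps$-test, and unitaries lift. Let $h$ be a small
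contraction, and let $f(\tau)=(\tau-\eps)_+$. Then $\|h-h_{f,f}\|\le2\eps$. Let $p_k$ be
the spectral projection for $(\eps,1]$ of a positive contractive lift $t_k$ of $t$. The
matricial subspace $\prod_\omega f(\theta_k)(p_kF_kp_k)$ contains $h_{f,f}A$. It lies in
$\her(h)$, because $h_{g,g}\le\eps^{-2}h$ is a unit for it when
$g(\tau)=\min\{1,\tau/\eps\}$. So the claim about sums follows from~(1).
\end{proof}

\begin{lem}\label{lem:criterion}
Let $(F_{i,k},\psi_{i,k},\phi_{i,k})$ witness $\ndim(A)\le n$, and let $\omega$ be a free
ultrafilter on $\NN$. The elements $h_i=(\phi_{i,k}\psi_{i,k}(1))_k$ of $A_\omega$ are
small, sum to $1$, and satisfy $h_ia=(\phi_{i,k}\psi_{i,k}(a))_k$ for $a\in A$. Conversely,
suppose that for every $\eps>0$ some ultrapower contains $m+1$ small elements whose sum is
within $\eps$ of $1$. Then $\ndim(A)\le m$.
\end{lem}
\begin{proof}
The c.p.\ maps $a\mapsto(\phi_{i,k}\psi_{i,k}(a))_k$ sum to the inclusion $A\to A_\omega$.
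By Arveson's Radon--Nikodym theorem, each is multiplication by an element commuting with
$A$. This proves the first statement.

For the converse, pass to an ultraproduct to make the sum equal to $1$. Each summand $h$
gives a c.p.c.\ map $\psi:A\to Q$ with $\theta\psi(a)=ha$. Since $A$ is separable and
nuclear, the Choi--Effros theorem lifts $\psi$ to c.p.c.\ maps $A\to F_k$. These and the
$\theta_k$ are the required approximations.
\end{proof}

\section{Colouring commutative subquotients}\label{sec:low}

Our first lemma merges two colours into one. It requires the second colour to approximate
the finite-dimensional algebra belonging to the first.

\begin{lem}\label{lem:merge}
Let $B$ be an ultrapower, let $A\subseteq S\subseteq B$, and let $m$ be an $S$-small
contraction. Let $F$ be finite-dimensional, let $\phi:F\to S$ be c.p.c.\ of order zero,
and put $h=\phi(1)$. For $0<\gamma<1$ there is a matricial subspace $X$ with the following
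property. If $x\in S$ and $q\in F$ are contractions with $\|xh-\phi(q)\|\le\gamma^3$ and
$\|hx-\phi(q)\|\le\gamma^3$, then $\dist((h+m)x,X)\le8\gamma$.
\end{lem}
\begin{proof}
Let $Q$, $\theta$, $\psi$, $t$ be associated to $m$ as in \eqref{eq:module}. Put
$c=\psi(h)$. Then $0\le c\le t$, and $t$ commutes with $\psi(S)$. Lift the order-zero map
$\psi\phi:F\to Q$ and take supporting homomorphisms in each coordinate. This gives a
homomorphism $\lambda:F\to Q$ with $\psi\phi(q)=c\lambda(q)=\lambda(q)c$. Averaging over the
unitary group of $F$ shows that $R=\lambda(1)Q\lambda(1)\cap\lambda(F)'$ is an
ultraproduct of finite-dimensional algebras.

Take $g\in C_0(0,1]_+$ equal to $1$ on $[\gamma^2,1]$. Since $t$ commutes with
$g(c)\lambda(F)$, the elements $c$ and $tg(c)$ are commuting self-adjoint elements of $R$.
Lin's theorem \cite{Lin} says that almost commuting self-adjoint contractive matrices are
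close to commuting self-adjoint matrices, uniformly in their size. So $c$ and $tg(c)$ have
commuting self-adjoint lifts. The spectral projections of the lifts of $c$ for
$(\gamma^2,\infty)$ define a projection $p\in R$ that commutes with $c$ and $tg(c)$, with
\[
cp\ge\gamma^2p\qquad\text{and}\qquad c(1-p)\le\gamma^2 .
\]
Since $g(c)p=p$, the projection $p$ commutes with $t$. Using spectral projections again,
choose a projection $r\le1-p$ in $Q$ that commutes with $t$, with $tr\ge2\gamma r$ and
$\|t(1-p-r)\|\le2\gamma$.

Define $\alpha(q)=\theta(tp\lambda(q))$ and $\Phi=(\phi-\gamma)_++\alpha$. The map $\alpha$
has order zero, and \eqref{eq:module} gives $\phi(q)\alpha(q')=\theta(cp\lambda(qq'))$. So
$\Phi:F\to B$ has order zero. Next, $\psi((h-\gamma)_+)=(c-\gamma t)_+$, and this
annihilates $r$ because $(c-\gamma t)_+(1-p)\le\gamma(\gamma-t)_+$. As $r\in trQ$,
equation \eqref{eq:module} gives $(h-\gamma)_+\theta(rQr)=0$. Also $\alpha(F)\theta(rQr)=0$.
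By Lemma~\ref{lem:orth}, $X=\Phi(F)+\theta(rQr)$ is matricial.

Let $x$ and $q$ be as in the statement. Then $\psi(x)c=t\psi(xh)$ is within $\gamma^3$ of
$tc\lambda(q)$, so $\|\psi(x)p-tp\lambda(q)\|\le\gamma$. In the same way
$\|p\psi(x)-tp\lambda(q)\|\le\gamma$. The product of $\psi(x)$ with $1-p-r$, on either
side, has norm at most $2\gamma$. Hence $\psi(x)$ is within $6\gamma$ of
$tp\lambda(q)+r\psi(x)r$, and $mx$ is within $6\gamma$ of $\alpha(q)+\theta(r\psi(x)r)$.
Finally, $hx$ is within $2\gamma$ of $(\phi-\gamma)_+(q)$.
\end{proof}

The merged colour can be used again as $m$ in Lemma~\ref{lem:merge}, but in general not as
$h$. So colourings must be merged starting from the one chosen last. The next definition
keeps track of this. A \emph{tuple} is a finite tuple $y$ of commuting central positive
contractions in an ultrapower. We write $C^*(y)$ for the $C^*$-algebra that it generates,
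with no unit adjoined, and $T(y)$ for the closed span of $C^*(y)A$.

\begin{dfn}
A tuple $y$ in $B$ is \emph{colourable} if there are positive contractions
$H_0,\dots,H_{d+1}$ in $B\cap T(y)'$ such that $\sum_iH_i$ acts as a unit on $T(y)$ and each
$H_iT(y)$ lies in a matricial subspace. A tuple $z$ in $A_\omega$ is \emph{extendable} if,
for every $r$ and every family of colourable $r$-tuples $y_k$ in ultrapowers $B_k$, the
tuple $(z,(y_k)_k)$ is colourable in $\prod_\omega B_k$.
\end{dfn}

\begin{lem}\label{lem:ext}
Let $z$ be an extendable tuple in $A_\omega$.
\begin{enumerate}
\item Every tuple in $C^*(z)$ is extendable.
\item In some enlargement, every positive element of $C^*(z)$ is a sum of $d+2$ small
elements.
\item If $z'_k$ are extendable $r$-tuples in ultrapowers $B_k$, then $(z'_k)_k$ and
$(z,(z'_k)_k)$ are extendable in $\prod_\omega B_k$.
\end{enumerate}
\end{lem}
\begin{proof}
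Statement (1) is immediate. For (2), take $y_k=0$ and write $x=\sum_ixH_i$. For (3), let
colourable tuples $y_{k,j}$ be given, where $j$ runs over the index set of $B_k$. Each
$(z'_k,(y_{k,j})_j)$ is colourable, and we apply extendability of $z$ to this family. Since
an ultraproduct of colourable tuples is colourable, we may in particular take $z=0$.
\end{proof}

\begin{lem}\label{lem:sharp}
Let $z\in A_\omega^c$ be a positive contraction. For $0\le i\le d+1$, let
$\phi_i:Q_i\to A_\omega$ be an ultraproduct of c.p.c.\ order-zero maps $\phi_{i,k}$ from
finite-dimensional algebras to $A$, and put $h_i=\phi_i(1)$. Suppose that $\sum_ih_i$ acts
as a unit on $T(z)$, and that for each contraction $x\in T(z)$ there are contractions
$q_i\in Q_i$ with $h_ix=xh_i=\phi_i(q_i)$. Then $z$ is extendable.
\end{lem}
\begin{proof}
Let $y_k$ be colourable $r$-tuples in $B_k$, with colours $H_{i,k}$, and put $y=(y_k)$.
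Fix $\delta>0$, and consider the elements
\begin{equation}\label{eq:test}
x=f(z,y)a,
\end{equation}
where $a\in A$ and $f\in C([0,1]\times[0,1]^r)$ are contractions, $f(0,0)=0$, and
$f(\sigma,\tau)=f(\sigma,0)$ for $|\tau|\le\delta$. As $\delta$ decreases, their spans
increase to a dense subspace of $T(z,y)$. By the $\eps$-test, it suffices to verify the
definition of colourability on these elements, up to an arbitrarily small error.

Let $\chi:[0,1]^r\to[0,1]$ be continuous, equal to $1$ at $0$, and zero for
$|\tau|\ge\delta$. The algebra $T(y_k)$ is an ideal of $S_k=C^*(A,y_k)$ and contains
$1-\chi(y_k)$. So the elements $m_{i,k}=(1-\chi(y_k))H_{i,k}$ are $S_k$-small, and their
sum over $i$ is $1-\chi(y_k)$. Define positive contractions
\[
H_i=\chi(y)h_i+(m_{i,k})_k .
\]
For $x$ as in \eqref{eq:test} we have $\chi(y)x=\chi(y)x_0$, where $x_0=f(z,0)a\in T(z)$.
Hence $H_i$ commutes with $x$, and $\sum_iH_ix=x$. Moreover
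$\chi(y)h_ix=x\chi(y)h_i=\chi(y)\phi_i(q_i)$ for a contraction $q_i$. Given $\gamma$, apply
Lemma~\ref{lem:merge} in $B_k$ to $m_{i,k}$ and the order-zero map
$\chi(y_k)\phi_{i,k}(\cdot)$, obtaining $X_{i,k}$. Since $x$ is represented by
contractions in the $S_k$, we get $\dist(H_ix,\prod_\omega X_{i,k})\le8\gamma$.
\end{proof}

\begin{prp}\label{prp:low}
Let $I_l\subseteq J_l$ be finitely many pairs of ideals of $A$ such that each $J_l/I_l$
has a full commutative hereditary subalgebra. Then some ultrapower $A_\omega$ contains an
extendable positive contraction $z$ with $(1-z)J_l\subseteq(I_l)_\omega$ for every $l$.
\end{prp}
\begin{proof}
First consider one pair $I\subseteq J$. By Brown's theorem, $J/I$ is stably isomorphic to
$C_0(X)$ for a space $X$ with $\dim X\le d$. Fix a free ultrafilter $\nu$ on $\NN$. A
quasicentral approximate unit of $I$ defines $e\in I_\nu\cap A'$ with $(1-e)I=0$. Let
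$E\subseteq A_\nu$ be the image of $C_0[0,1)\otimes J$ under $f\otimes x\mapsto f(e)x$. It
is a quotient of $C_0[0,1)\otimes J/I$. Decomposition rank equals covering dimension for
commutative algebras, is invariant under stable isomorphism, and does not increase in
quotients \cite[Section~3]{KW}. So $E$ has decomposition rank at most $d+1$.

Let $(t_k)$ be a quasicentral approximate unit of $J$, and put
$z=((1-e)t_k)_k\in(A_\nu)_\nu$. Then $z$ is central, $T(z)\subseteq E_\nu$, and $(1-z)x=ex$
for $x\in J$. Since $T(z)$ is separable, decomposition-rank approximations of $E$ induce
c.p.c.\ maps $\psi:T(z)\to\bigoplus_{i=0}^{d+1}Q_i$ and $\phi:\bigoplus_iQ_i\to E_\nu$ with
$\phi\psi(x)=x$. The Schwarz inequality gives
\[
x^*x\le\phi(\psi(x)^*\psi(x))\le\phi\psi(x^*x)=x^*x,
\]
and likewise for $xx^*$. So $\psi(x)$ is in the multiplicative domain of $\phi$, and
$\phi(1_{Q_i})x=x\phi(1_{Q_i})=\phi(1_{Q_i}\psi(x))$. After lifting the order-zero maps
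into $E$ to sequences of order-zero maps into $A$, we can apply Lemma~\ref{lem:sharp}. So
$z$ is extendable.

For several pairs, Lemma~\ref{lem:ext}(3) puts the resulting elements $z_l$ into one
extendable tuple in a common enlargement. Take $z=1-\prod_l(1-z_l)$ and use
Lemma~\ref{lem:ext}(1).
\end{proof}

\section{Central sequences away from commutative subquotients}\label{sec:central}

Following \cite{RT}, we obtain central sequences from the relative commutants of the
finite-dimensional approximations of $A$.

\begin{ntn}\label{ntn:D}
Take $\omega$, $F_{i,k}$, $\psi_{i,k}$, $\phi_{i,k}$ and $h_i$ as in
Lemma~\ref{lem:criterion}. Put $t_{i,k}=\psi_{i,k}(1)$, and let $\pi_{i,k}$ be the
supporting homomorphism of $\phi_{i,k}$. Choose $\eps_k>0$ tending to $0$ along $\omega$
so slowly that
\begin{equation}\label{eq:slow}
\lim_\omega\eps_k^{-1}\|a\phi_{i,k}(t_{i,k})-\phi_{i,k}\psi_{i,k}(a)\|=0
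\end{equation}
for all $i$ and all $a$ in a countable dense self-adjoint subset of $A$. Put
\[
\phi^\circ_{i,k}=(\phi_{i,k}-\eps_k)_+,\qquad s_{i,k}=\phi^\circ_{i,k}(1),\qquad
D_{i,k}=\her(s_{i,k})\cap\pi_{i,k}(F_{i,k})'.
\]
Choose a minimal projection $p$ in each simple summand of $F_{i,k}$. Then
$c\mapsto(\pi_{i,k}(p)c)_p$ is an isomorphism
\begin{equation}\label{eq:D}
D_{i,k}\cong\bigoplus_p\her(\phi^\circ_{i,k}(p)).
\end{equation}
In particular $\ndim(D_{i,k})\le n$.
\end{ntn}

\begin{lem}\label{lem:Gamma}
Let $B_k=A_{\omega_k}$ be ultrapowers, and put $B=\prod_\omega B_k$ and
$\Dd_i=\prod_\omega(D_{i,k})_{\omega_k}$. The formula
$\Gamma_i(c)=(\pi_{i,k}(t_{i,k})c_k)_k$ defines a c.p.c.\ order-zero map
$\Gamma_i:\Dd_i\to B^c$. For $y\in\prod_\omega B_k^c$, the element $ys_i:=(y_ks_{i,k})_k$
belongs to $\Dd_i$, and $\sum_i\Gamma_i(ys_i)=y$.
\end{lem}
\begin{proof}
We drop the subscripts $i,k$. The map has order zero because $\pi(t)$ commutes with $D$. A
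contraction $c\in D$ can be written as $\phi(1)c'$ with $\|c'\|\le\eps_k^{-1}$. So
\eqref{eq:slow} gives $\|a\pi(t)c-\pi(\psi(a))c\|\to0$ along $\omega$, uniformly in $c$.
Taking adjoints, and using that $c$ commutes with $\pi(F)$, we see that $\Gamma_i$ has
central values.

For $y\in B_k^c$, the element $ys=s^{1/2}ys^{1/2}$ commutes with $\pi(F)$. Averaging a
representative over the unitary group of $F$ shows that $ys\in D_{\omega_k}$. Finally,
$\Gamma_i(ys_i)=yh_i$.
\end{proof}

\begin{lem}\label{lem:nilp}
Let $K$ be a separable $C^*$-algebra without characters, with $\ndim(K)\le n$. For each
positive contraction $c\in K$ and each $\eps>0$, there are $2(n+1)$ contractions $b_j\in K$
with $b_j^2=0$ and $c\le\eps+\sum_j(b_j^*b_j+b_jb_j^*)$.
\end{lem}
\begin{proof}
By \cite[Proposition~3.2]{WZ}, we may choose approximations for $K$ whose maps $\psi_{i,k}$
are asymptotically of order zero. A weak$^*$ limit, as $k\to\infty$, of their components in
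one-dimensional summands is an order-zero functional. It is a multiple of a character, and
hence is zero. So we may discard all one-dimensional summands. For large $k$ we have
$c\le\eps+\sum_i\phi_{i,k}(1)$. A finite-dimensional algebra without one-dimensional
summands contains partial isometries $v_1,v_2$ of square zero with
$\sum_j(v_j^*v_j+v_jv_j^*)\ge1$. Take their images under the maps $\phi_{i,k}^{1/2}$.
\end{proof}

\begin{prp}\label{prp:stage}
Some ultrapower $B$ contains an extendable positive contraction $z$ and finitely many
central elements $b_j$ such that $b_j^2=0$ and $1-z\le\sum_j(b_j^*b_j+b_jb_j^*)$.
\end{prp}
\begin{proof}
Fix $k$. For each $i$ and each summand $H=\her(a)$ in \eqref{eq:D}, where
$a=\phi^\circ_{i,k}(p)$, let $K$ be the commutator ideal of $H$. Let $I\subseteq J$ be the
ideals of $A$ generated by $K$ and $H$. Then $I\cap H=K$, and $H/K$ is a full commutative
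hereditary subalgebra of $J/I$. Proposition~\ref{prp:low}, applied to these finitely many
pairs, gives an extendable $z_k$ in an ultrapower $B_k=A_{\omega_k}$. For each summand,
\[
(1-z_k)a=a^{1/3}\big((1-z_k)a^{1/3}\big)a^{1/3}\in K_{\omega_k}.
\]
So $(1-z_k)s_{i,k}$ lies in the ultrapower of the commutator ideal of $D_{i,k}$. That
ideal has nuclear dimension at most $n$. It has no characters, because a character would
extend to $D_{i,k}$.

By Lemma~\ref{lem:ext}, $z=(z_k)$ is extendable in $B=\prod_\omega B_k$. Applying
Lemma~\ref{lem:nilp} in each coordinate gives $2(n+1)$ contractions $b_{ij}\in\Dd_i$ of
square zero with $(1-z)s_i\le\sum_j(b_{ij}^*b_{ij}+b_{ij}b_{ij}^*)$. By
Lemma~\ref{lem:Gamma}, the elements $\Gamma_i^{1/2}(b_{ij})$ are as required.
\end{proof}

Let $U=C^*(1,z,\{b_j\})$, and let $a_1,\dots,a_r$ be the real and imaginary parts of the
$b_j$. Let $V$ be the maximal tensor product of $r+1$ copies of $U$, indicated by
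superscripts. Define elements of $V$ by
\[
e=\prod_{l=0}^r(1-z^{(l)})\qquad\text{and}\qquad
x=\sum_{0\le l<l'\le r}\ \sum_{j=1}^ra_j^{(l)}a_j^{(l')}.
\]

\begin{lem}\label{lem:nonscalar}
If $\sigma$ is an irreducible representation of $V$ and $\sigma(x)$ is a scalar, then
$\sigma(e)=0$.
\end{lem}
\begin{proof}
The restrictions $\sigma_l$ of $\sigma$ to the copies of $U$ generate commuting factors.
By a theorem of Murray and von Neumann, multiplication is therefore injective on the
algebraic tensor product of the $\sigma_l(U)$. Suppose that $\sigma(e)\ne0$. For each $l$,
some $\sigma_l(b_j)$ is nonzero and nilpotent, so some $\sigma_l(a_j)$ is not a scalar.
Choose a difference $\lambda_l$ of two states of $\sigma_l(U)$ for which the vector
$\xi_l=(\lambda_l(\sigma_l(a_j)))_j\in\RR^r$ is nonzero. For $l<l'$, apply to $\sigma(x)$
the tensor product of $\lambda_l$, $\lambda_{l'}$ and states of the other factors. The
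result is $\langle\xi_l,\xi_{l'}\rangle$, and it is zero because $\sigma(x)$ is a scalar.
So $\RR^r$ contains $r+1$ nonzero orthogonal vectors, which is impossible.
\end{proof}

For a finite family $\Vv$ of unitaries, write
$\Psi_\Vv(y)=|\Vv|^{-1}\sum_{v\in\Vv}vyv^*$.

\begin{prp}\label{prp:haar}
For every $\delta>0$, some ultrapower contains a central positive contraction $u$, a
central unitary $w$ and a finite family $\Vv$ of central unitaries such that
\begin{enumerate}
\item $1-u$ is a sum of $d+2$ small elements;
\item $\|[w,u]\|\le2\delta$, and $\|[v,u]\|\le2\delta$ for $v\in\Vv$; and
\item $\|\Psi_\Vv(w^p)u\|\le4\delta$ for all integers $p$ with $0<|p|\le1/\delta$.
\end{enumerate}
\end{prp}
\begin{proof}
Consider the states $\rho$ of $V$ with $\rho((vxv^*-x)^2)=0$ for every unitary $v\in V$
satisfying $\|v-1\|\le\delta$. They form a closed face of the state space. Let $\rho$ be a
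pure state in this face, with GNS representation $\sigma$ and cyclic vector $\xi$.
Differentiating along one-parameter unitary groups gives $[y,\sigma(x)]\xi=0$ for all
$y\in\sigma(V)$, and hence for all bounded operators $y$. Taking $y$ of rank one shows that
$\sigma(x)$ is a scalar, so $\rho(e)=0$ by Lemma~\ref{lem:nonscalar}. By the Krein--Milman
theorem, every state in the face vanishes on $e$.

The set of states with $\rho(e)\ge\delta$ is compact. So there are $c>0$ and a finite set
$\Vv_0\ni1$ of unitaries within $\delta$ of $1$ such that
\[
P:=\Psi_{\Vv_0}(x^2)-\Psi_{\Vv_0}(x)^2
=\frac1{2|\Vv_0|^2}\sum_{v,v'\in\Vv_0}(vxv^*-v'xv'^*)^2
\]
satisfies $\rho(P)\ge c$ whenever $\rho(e)\ge\delta$. Thus $P\ge c(e-\delta)$. For
$\tau\in\RR$, put $T_\tau=\Psi_{\Vv_0}(\exp(i\tau x))$. Taylor expansion gives
$T_\tau^*T_\tau=1-\tau^2P+O(|\tau|^3)$. So for sufficiently small $|\tau|$,
\begin{equation}\label{eq:decay}
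T_\tau^*T_\tau\le1-c\tau^2(e-2\delta)\le\exp(-c\tau^2(e-2\delta)).
\end{equation}

In the maximal tensor product of $M$ copies of $V$, put
\[
u=\frac1M\sum_{l=1}^Me^{(l)},\qquad w=\exp(iM^{-1/3}x)^{\otimes M},\qquad
\Vv=(v_1\otimes\dots\otimes v_M)_{v_1,\dots,v_M\in\Vv_0}.
\]
Then $\|[v,u]\|\le2\delta$ for $v\in\Vv$, and $\|[w,u]\|\le2M^{-1/3}\|x\|$. Fix $p\ne0$.
The element $R=\Psi_\Vv(w^p)$ is the $M$th tensor power of $T_\tau$ with
$\tau=pM^{-1/3}$. For large $M$, inequality \eqref{eq:decay} gives
$R^*R\le\exp(-cp^2M^{1/3}(u-2\delta))$, and hence
\[
\|R(u-3\delta)_+\|^2\le\exp(-cp^2M^{1/3}\delta).
\]
So (2) and (3) hold when $M$ is large.

Let $B$ be as in Proposition~\ref{prp:stage}. The copies of $U$ in $B^{(M(r+1))}$ are
central and commute with one another, so we may map $u$, $w$ and $\Vv$ into that algebra.
The copies of $z$ form an extendable tuple by Lemma~\ref{lem:ext}(3), and $1-u$ is a
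polynomial in them with no constant term. So (1) holds in an enlargement, by
Lemma~\ref{lem:ext}(2).
\end{proof}

\section{Two-coloured approximations}\label{sec:two}

We need three preparations: a comparison lemma, a supply of small elements that are large
on average, and a path of unitaries that reorders eigenvalues.

Put $N=(n+1)^2$. For positive contractions $a,b\in B^c$, write $a\lhd b$ if there are
finitely many $y_l\in\overline{bB^c}$ with
\[
\Big\|\sum_ly_ly_l^*\Big\|\le\frac12\qquad\text{and}\qquad a\Big(\sum_ly_l^*y_l\Big)a\ge a^2.
\]
The next lemma is a variant of the comparison theorems in \cite{Rob,RT}.

\begin{lem}\label{lem:compare}
Let $B$ be an ultrapower, and suppose that $a\lhd b_j$ for mutually orthogonal
$b_1,\dots,b_N\in B^c$. Then $a\precsim\sum_jb_j$ in $\tilde B^c$ for some enlargement
$\tilde B$ of $B$.
\end{lem}
\begin{proof}
By \cite[Proposition~3.2]{WZ}, the inclusion $D_{i,k}\to(D_{i,k})_\omega$ is a sum of
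$n+1$ maps, each a composition of two c.p.c.\ order-zero maps through an ultraproduct of
finite-dimensional algebras. Write $B=A_\nu$. Take the ultrapowers of these maps along
$\nu$, and then their ultraproducts over $k$. Precompose with the order-zero maps
$y\mapsto ys_i$, and postcompose with the maps $\Gamma_i$ of Lemma~\ref{lem:Gamma} for
$B_k=(A_\omega)_\nu$. We obtain an enlargement $\tilde B$, ultraproducts $Q_1,\dots,Q_N$ of
finite-dimensional algebras, and c.p.c.\ order-zero maps $\sigma_j:B^c\to Q_j$ and
$\rho_j:Q_j\to\tilde B^c$ such that $\sum_j\rho_j\sigma_j$ is the inclusion. It suffices to
show that $\sigma_j(a)\precsim\sigma_j(b_j)$, for then
\[
a\precsim\bigoplus_j\rho_j\sigma_j(a)\precsim\bigoplus_j\rho_j\sigma_j(b_j)\precsim\sum_jb_j .
\]

Drop the index $j$, write $\sigma=t\pi(\cdot)$, and fix $\eps>0$. Choose a projection
$p\in\her((\sigma(a)-\eps)_+)$ that is a unit for $(\sigma(a)-2\eps)_+$. Take
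$f\in C_0(0,1]_+$ equal to $1$ on $[\eps,1]$, so that $f(t)p=p$. The elements
$Y_l=f(\sigma)(y_l)p=\pi(y_l)p$ lie in $\overline{\sigma(b)Q}$, and satisfy
$\sum Y_l^*Y_l\ge p$ and $\|\sum Y_lY_l^*\|\le\frac12$. Since $Q$ has real rank zero, there
is a projection $q\in\her(\sigma(b))$ with $\sum Y_l^*qY_l\ge\frac34p$. Lift $p$ and $q$ to
projections $p_k$ and $q_k$, and lift $qY_l$ to $Y_{l,k}=q_kY_{l,k}p_k$. For almost all $k$,
\[
\sum_lY_{l,k}^*Y_{l,k}\ge\tfrac23p_k\qquad\text{and}\qquad\sum_lY_{l,k}Y_{l,k}^*\le\tfrac23q_k .
\]
Taking traces in each simple summand gives $p_k\precsim q_k$. So
$(\sigma(a)-2\eps)_+\precsim p\precsim q\precsim\sigma(b)$.
\end{proof}

\begin{lem}\label{lem:tiles}
For every $\delta>0$, some ultrapower contains central positive contractions $g_\mu$ and
$e_\mu$ ($1\le\mu\le P$) such that $g_\mu$ is small, $g_\mu e_\mu=e_\mu$, and
$P^{-1}\sum_\mu e_\mu\ge1-\delta$.
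\end{lem}
\begin{proof}
Fix $L\in\NN$ and put $f_l(\tau)=\min\{1,(L\tau-l)_+\}$. Then $f_lf_{l+1}=f_{l+1}$, and the
mean of $f_0,\dots,f_{L-1}$ is the identity on $[0,1]$. Choose $h$ from the elements
$h_0,\dots,h_n$ of Lemma~\ref{lem:criterion}, and choose $l,l'\in\{0,\dots,L-1\}$, all
uniformly and independently at random. Write $h[j]=h_{f_{l+j},f_{l'+j}}$, and put
\[
q=1-h[0],\qquad r=1-h[1],\qquad g=h[2],\qquad e=h[3].
\]
Then $rq=q$, $gr=0$ and $ge=e$. The expectation of $q$ is $n/(n+1)$, and that of $e$ is at
least $1/(n+1)-6/L$.

Make independent choices in the $m$ copies of $A_\omega$ in $(A_\omega)^{(m)}$, and put
\[
\tilde g=\sum_{j=1}^mr^{(1)}\cdots r^{(j-1)}g^{(j)},\qquad
\tilde e=\sum_{j=1}^mq^{(1)}\cdots q^{(j-1)}e^{(j)}.
\]
The summands of $\tilde g$ are orthogonal. They are small because $g^{(j)}$ is
$(A_\omega)^{(j-1)}$-small. So $\tilde g$ is a small contraction by Lemma~\ref{lem:orth}, and
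$\tilde g\tilde e=\tilde e$. The expectation of $\tilde e$ is at least
$\big(1-(\frac n{n+1})^m\big)\big(1-\frac{6(n+1)}L\big)$. Take $m$ and $L$ large, and let
$\mu$ enumerate the outcomes.
\end{proof}

For $L\ge3$ and $\tau\in[0,1]$, put
$\Delta(\tau)=\diag(\tau,\frac1L,\frac2L,\dots,\frac{L-2}L)$, with respect to an
orthonormal basis $\xi_0,\dots,\xi_{L-2}$.

\begin{lem}\label{lem:sort}
There is a continuous path of unitaries $W(\tau)$, $\tau\in[0,1]$, such that
\[
\|W(\tau)^*\Delta(\tau)W(\tau)-\Delta(0)\|\le4/L,
\]
and such that $W(\tau)\xi_j=\xi_j$ whenever $j\ge1$ and $\tau\le(j+1)/L$.
\end{lem}
\begin{proof}
Let $W_j$ be the cyclic permutation $\xi_0\mapsto\xi_1\mapsto\dots\mapsto\xi_j\mapsto\xi_0$.
Put $W(\tau)=1$ for $\tau\le2/L$. For $1\le j\le L-2$ and
$\tau\in[\frac{j+1}L,\frac{j+2}L]$, put $W(\tau)=W_{j-1}R(\tau)$, where $R$ is a unitary
path in the plane of $\xi_{j-1}$ and $\xi_j$ from the identity to the transposition. This
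piece ends at $W_j$. On this interval $W_{j-1}^*\Delta(\tau)W_{j-1}$ is within $3/L$ of
$\Delta(0)$, and conjugation by $R(\tau)$ moves $\Delta(0)$ by at most $1/L$.
\end{proof}

\begin{prp}\label{prp:two}
For every $\eps>0$, some ultrapower contains a central positive contraction $u$ such that
$1-u$ is a sum of $d+2$ small elements and $u$ is within $\eps$ of a sum of two small
elements.
\end{prp}
\begin{proof}
Apply Proposition~\ref{prp:haar} with $\delta=1/k$ to obtain $u_k$, $w_k$ and $\Vv_k$ in
ultrapowers $B_k=A_{\omega_k}$. In $\prod_\omega B_k$, the elements $u=(u_k)$ and $w=(w_k)$
commute, and $1-u$ is a sum of $d+2$ small elements. The unital c.p.\ map
$\Psi=(\Psi_{\Vv_k})_k$ is a $C^*(u)$-bimodule map, and $\Psi(w^p)u=0$ for $p\ne0$. Hence,
with normalised Haar measure on $\TT$,
\begin{equation}\label{eq:average}
\Psi(F(u,w))=\int_\TT F(u,\zeta)\,d\zeta\qquad\text{for }F\in C_0((0,1]\times\TT).
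\end{equation}
These facts persist when the $B_k$ are enlarged. Let $\kappa$ be either of the functions
$\zeta\mapsto\frac12(1\pm\operatorname{Re}\zeta)$, and let $L\ge3$. Since the two functions
sum to $1$, it suffices to show that, after enlarging the $B_k$, the element $u\kappa(w)$ is
within $9/L$ of a small element.

\emph{Step 1: a small model.} Put $I_j=[(j-\frac12)/L,\,j/L]$ for $1\le j\le L$. Let
$\vartheta:[0,1]\to[0,1]$ be continuous and nondecreasing, with $\vartheta(0)=0$ and
$\vartheta=j/L$ on $I_j$. Then $y=\vartheta(u\kappa(w))$ is within $1/L$ of $u\kappa(w)$.
For each $j$, choose nonzero continuous functions
$\beta_{j,1},\dots,\beta_{j,N}:[0,1]\to[0,1]$ with disjoint supports in $I_j$. By
compactness, there is $\gamma\in(0,1]$ such that
\begin{equation}\label{eq:bands}
\int_\TT\beta_{j,i}(\tau\kappa(\zeta))\,d\zeta\ge\gamma
\qquad\text{for all $i,j$ and all }\tau\in[j/L,1].
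\end{equation}

Put $\delta=\gamma/100$, and take $g_\mu$ and $e_\mu$ in an ultrapower $C$ as in
Lemma~\ref{lem:tiles}. Replace $B_k$ by its enlargement $C_{\omega_k}$. The constant
sequences $g_\mu$ and $e_\mu$ then commute with $u_k$, $w_k$ and $\Vv_k$, and each $g_\mu$
is $C^*(A,u,w)$-small. Choose continuous $f_\mu,f'_\mu:\TT\to[0,1]$ such that the $f_\mu$
have disjoint supports, $f_\mu f'_\mu=f'_\mu$, and $\int f'_\mu=(1-\delta)/P$. Put
\[
g=\sum_\mu f_\mu(w)g_\mu,\qquad e=\sum_\mu f'_\mu(w)e_\mu,\qquad y'=yg .
\]
Then $u,w,g,e$ commute, and $ge=e$. The element $y'$ is an orthogonal sum of the small
elements $yf_\mu(w)g_\mu$, so it is small. We will show that $y$ is almost unitarily
equivalent to $y'$.

\emph{Step 2: comparison.} Fix $1\le j\le L-2$. Let $\alpha:[0,1]\to[0,1]$ be continuous,
equal to $0$ on $[0,j/L]$ and to $1$ on $[(j+1)/L,1]$. Put
\[
a_j=\alpha(u)(1-e)\qquad\text{and}\qquad b_{j,i}=\beta_{j,i}(u\kappa(w))e .
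\]
We have $b_{j,i}\ge\alpha(u)\beta_{j,i}(u\kappa(w))-a_j$. So \eqref{eq:average} and
\eqref{eq:bands} give
\begin{equation}\label{eq:sizes}
\Psi(a_j)=\alpha(u)\Big(1-\frac{1-\delta}P\sum_\mu e_\mu\Big)\le2\delta\,\alpha(u)
\qquad\text{and}\qquad\Psi(b_{j,i})\ge\frac\gamma2\,\alpha(u).
\end{equation}
The positive elements $b_{j,1},\dots,b_{j,N}$ and $|y-j/L|+(1-g)$ of $\prod_\omega B_k^c$
are mutually orthogonal. Lift them to mutually orthogonal positive elements of the $B_k^c$,
without increasing norms, and lift $a_j$ to positive contractions. Write $a$ and $b$ for
the $k$th coordinates of $a_j$ and $b_{j,i}$, and put
\[
Y_{v,v'}=(20/\gamma)^{1/2}\,|\Vv_k|^{-1}\,b^{1/2}v'^*va\qquad(v,v'\in\Vv_k).
\]
The unitaries in $\Vv_k$ commute with $u_k$ up to $2/k$, and $\alpha(u)\ge a_j$. So
\eqref{eq:sizes} gives, with errors tending to $0$ along $\omega$,
\begin{gather*}
\sum_{v,v'}Y_{v,v'}^*Y_{v,v'}=\frac{20}{\gamma|\Vv_k|}\sum_vav^*\Psi_{\Vv_k}(b)va\ge10a^3-o(1),\\
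\Big\|\sum_{v,v'}Y_{v,v'}Y_{v,v'}^*\Big\|\le\frac{20}\gamma\|\Psi_{\Vv_k}(a^2)\|\le\frac25+o(1).
\end{gather*}
Hence $(a-\frac12)_+\lhd b$ for almost all $k$. By Lemma~\ref{lem:compare}, after enlarging
$B_k$ we can write $4(a-\frac34)_+=x^*x$, where $x$ is central and $xx^*$ lies in the
hereditary subalgebra generated by the lifts of $b_{j,1},\dots,b_{j,N}$. These contractions
define a central element $x_j$ of the ultraproduct with
\begin{equation}\label{eq:xj}
x_j^*x_j=4(a_j-\tfrac34)_+,\qquad yx_j=\tfrac jLx_j,\qquad gx_j=x_j .
\end{equation}

\emph{Step 3: the unitary.} Identify $C^*(1,u,w,g,e)$ with $C(\Omega)$. Define open subsets
of $\Omega$ by $O_0=\{g<1\}$ and $O_j=O_0\cap\{y>(j+1)/L\}$ for $1\le j\le L-2$. On $O_j$ we
have $e=0$ and $u\ge(j+1)/L$, so $a_j=1$ there. Put $x_0=1$. By \eqref{eq:xj},
\[
f\,x_i^*x_j\,f'=\delta_{i,j}ff'\qquad\text{for }f\in C_0(O_i),\ f'\in C_0(O_j),\ 0\le i,j\le L-2.
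\]
Let $\Ee$ be the $C^*$-algebra of matrices $f=(f_{ij})_{i,j=0}^{L-2}$ with
$f_{ij}\in C_0(O_i\cap O_j)$. Then $\Theta(f)=\sum_{i,j}x_if_{ij}x_j^*$ is a homomorphism on
$\Ee$ with central values. By \eqref{eq:xj} again,
\[
\Theta(f)y=\Theta(f\Delta(y)),\qquad y'\Theta(f)=\Theta(\Delta(y')f),\qquad
y-y'=\Theta(\Delta(y)-\Delta(y')).
\]

Take $W$ from Lemma~\ref{lem:sort}, and put $Z=W(y')W(y)^*$, a unitary matrix over
$C(\Omega)$. Outside $O_0$ we have $y'=y$, so $Z=1$. At points where $y\le(j+1)/L$, with
$j\ge1$, we also have $y'\le(j+1)/L$, so the $j$th row and column of $Z-1$ vanish. Thus
$Z-1\in\Ee$, and $\tilde Z=1+\Theta(Z-1)$ is a central unitary. Finally,
\[
\|\tilde Zy-y'\tilde Z\|=\|\Theta(Z\Delta(y)-\Delta(y')Z)\|\le8/L .
\]
So $u\kappa(w)$ is within $9/L$ of the small element $\tilde Z^*y'\tilde Z$.
\end{proof}

\section{Nuclear dimension and commutative subquotients}\label{sec:main}

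We now drop the standing hypotheses on $A$. We first record how $\cdim$ behaves. We use the
countable sum theorem in the following form: a separable metrisable space that is a
countable union of locally closed subsets of dimension at most $m$ has dimension at
most~$m$.

\begin{lem}\label{lem:cdim}
Let $A$ and $B$ be separable $C^*$-algebras.
\begin{enumerate}
\item If $(I_\alpha)$ is a composition series for $A$, then
$\cdim(A)=\sup_\alpha\cdim(I_{\alpha+1}/I_\alpha)$.
\item If $A$ and $B$ are nuclear, then $\cdim(A\otimes B)\le\cdim(A)+\cdim(B)$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The inequality $\ge$ is clear. Let $C_0(X)$ be hereditary in a quotient of $A$.
Intersecting it with the images of the $I_\alpha$ partitions $X$ into countably many
nonempty locally closed sets $X_\alpha$, and $C_0(X_\alpha)$ is hereditary in a quotient of
$I_{\alpha+1}/I_\alpha$. Apply the countable sum theorem.

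(2) Let $(a_j)$ be dense in $A_+$, and let $X_j$ be the character space of
$\her((a_j-\frac12)_+)$. It is a locally closed subset of $\Prim(A)$, and
$\dim X_j\le\cdim(A)$. If the range of an irreducible representation $\pi$ contains a
nonzero compact operator, then it contains a rank-one projection. Some
$\pi((a_j-\frac12)_+)$ then has rank one, so $\ker\pi\in X_j$. Define $Y_l\subseteq\Prim(B)$
in the same way.

Let $C_0(X)$ be hereditary in a quotient of $A\otimes B$. By nuclearity we may regard $X$
as a subspace of $\Prim(A)\times\Prim(B)$. If $\pi$ and $\rho$ are irreducible and
$(\ker\pi,\ker\rho)\in X$, then $\pi(A)\otimes\rho(B)$ contains a rank-one projection.
Slice maps give nonzero compact operators in $\pi(A)$ and in $\rho(B)$. So $X$ is covered
by the sets $X_j\times Y_l$, each of dimension at most $\cdim(A)+\cdim(B)$. Apply the
countable sum theorem again.
\end{proof}

\begin{thm}\label{thm:main}
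Every separable $C^*$-algebra $A$ of finite nuclear dimension satisfies
\[
\cdim(A)\le\ndim(A)\le\cdim(A)+3 .
\]
\end{thm}
\begin{proof}
Nuclear dimension does not increase in quotients or hereditary subalgebras, and
$\ndim(C_0(X))=\dim X$ \cite[Propositions 2.3--2.5]{WZ}. This gives the lower bound.
Unitisation changes neither $\ndim$ \cite[Remark~2.11]{WZ} nor $\cdim$
(Lemma~\ref{lem:cdim}), so we may assume that $A$ is unital. By Proposition~\ref{prp:two},
for every $\eps>0$ some ultrapower contains $\cdim(A)+4$ small elements whose sum is within
$\eps$ of $1$. Lemma~\ref{lem:criterion} gives the upper bound.
\end{proof}

\begin{cor}
Let $A$ be a separable $C^*$-algebra. If $\cdim(A)\le1$, then $\ndim(A)$ is at most $4$ or
infinite. If $A$ has real rank zero, then $\ndim(A)$ is at most $3$ or infinite.
\end{cor}
\begin{proof}
Real rank zero passes to quotients and hereditary subalgebras, so it forces $\cdim(A)=0$.
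Both statements now follow from Theorem~\ref{thm:main}.
\end{proof}

\begin{cor}
Let $(I_\alpha)$ be a composition series for a separable $C^*$-algebra $A$, and suppose that
each $I_{\alpha+1}/I_\alpha$ has finite nuclear dimension. Then
\[
\ndim(A)\le3+\sup_\alpha\cdim(I_{\alpha+1}/I_\alpha)\le3+\sup_\alpha\ndim(I_{\alpha+1}/I_\alpha).
\]
In particular, $\ndim(A)\le3+\max\{\ndim(I),\ndim(A/I)\}$ for every ideal $I$ of every
separable $C^*$-algebra $A$.
\end{cor}
\begin{proof}
Let $m$ be the first supremum, which we may assume is finite. By Lemma~\ref{lem:cdim},
$\cdim(I_\alpha)\le m$ for every $\alpha$. We show by transfinite induction that
$\ndim(I_\alpha)\le m+3$. At a successor ordinal, the nuclear dimension is finite by
\cite[Proposition~2.9]{WZ}, and Theorem~\ref{thm:main} gives the bound. At a limit ordinal,
the bound passes to the inductive limit by \cite[Proposition~2.3]{WZ}.
\end{proof}

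\begin{cor}
If $A_1,\dots,A_r$ are separable $C^*$-algebras of finite nuclear dimension, then
\[
\ndim(A_1\otimes\dots\otimes A_r)\le3+\sum_{i=1}^r\cdim(A_i)\le3+\sum_{i=1}^r\ndim(A_i).
\]
\end{cor}
\begin{proof}
The left-hand side is finite by \cite[Proposition~2.3]{WZ}. Apply Theorem~\ref{thm:main}
and Lemma~\ref{lem:cdim}(2).
\end{proof}

\begin{rmk}
Suppose that $A$ is separable and unital, has finite nuclear dimension, and has no quotient
with a nonzero commutative hereditary subalgebra. Then $I=J$ throughout the proof of
Proposition~\ref{prp:stage}, so we may take $z=0$ and $u=1$. Only the two colours of
Proposition~\ref{prp:two} remain, and $\ndim(A)\le1$. This case is contained in
\cite{OAI}. Since UCT-Kirchberg algebras have finite nuclear dimension \cite{WZ} and are
stably isomorphic to unital algebras, it recovers the theorem of \cite{RSS}.
\end{rmk}

\end{document}
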